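\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\Prob}{\mathbb P}

\D​eclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title[Relative equilibrium states for random diffeomorphisms]{Finiteness of relative
equilibrium states for smooth random diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A factor map from a shift of finite type has only finitely many ergodic relative equilibrium
states over an ergodic measure on the base. We prove a counterpart for smooth systems, in which
$C^\infty$ diffeomorphisms of a compact manifold are composed in an order chosen by an arbitrary
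ergodic process. On a surface, for any H\"older potential, either some relative equilibrium state
has zero relative entropy or there are finitely many ergodic ones, each of finite multiplicity.
In higher dimensions, finiteness holds whenever disks of low dimension do not carry the full pressure.

With a one-point base, this gives a short proof of the finiteness theorem of Buzzi, Crovisier and
Sarig, and shows that Buzzi's entropy-hyperbolic diffeomorphisms have finitely many ergodic
measures of maximal entropy in every dimension. The proof uses the multiplicative ergodic theorem,
Yomdin's estimates and a splicing argument from symbolic dynamics. It needs no Markov partition.
\end{abstract}

\section{Introduction}

Let $(Z,\nu)$ be a standard probability space and let $\sigma\colon Z\to Z$ be invertible,
measure-preserving and ergodic. Let $M$ be a compact smooth manifold without boundary, of dimension
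$d\ge2$. We embed $M$ in a Euclidean space, which we use to measure distances and derivatives.
A \emph{smooth random diffeomorphism} is a skew product
$$
T(z,x)=(\sigma z,f_z(x)),
$$
where $(f_z)_{z\in Z}$ is a measurable family of $C^\infty$ diffeomorphisms of $M$ and, for each $r$,
the $C^r$ norms of $f_z$ and $f_z^{-1}$ are bounded independently of $z$. A \emph{potential} is a bounded
measurable function $\phi$ on $Z\times M$ which is H\"older continuous in $x$, with exponent and constant
independent of $z$. We write $T^n(z,x)=(\sigma^nz,f^n_z(x))$ and $S_n\phi=\sum_{i=0}^{n-1}\phi\circ T^i$.

Let $\MM$ be the set of $T$-invariant probability measures that project to $\nu$, and let $h(\mu)$
be the entropy of $\mu\in\MM$ relative to $Z$. The \emph{relative pressure} is
$$
P=\sup_{\mu\in\MM}\Big(h(\mu)+\int\phi\,d\mu\Big),
$$
and a measure attaining the supremum is a \emph{relative equilibrium state}. For $\phi=0$ these are the
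measures of relative maximal entropy.

For factor maps from a shift of finite type, the number of ergodic relative equilibrium states is well
understood. Petersen, Quas and Shin \cite{PQS} showed that it is finite when $\phi=0$. It was
bounded by the class degree in \cite{AQ,AAY}, and Antonioli, Hong and Quas \cite{AHQ} identified
it, when the states are counted with the multiplicities of Yoo \cite{Yoo}, as the dimension of the top Oseledets space of a
cocycle of transfer operators. These results require no mixing of the base. They depend
on the finite type property, which lets one cut and rejoin two orbits whenever they pass through the same symbol.

For smooth maps the question is hard even when $Z$ is a point. Newhouse \cite{Newhouse}
proved that $C^\infty$ maps have measures of maximal entropy. For surface diffeomorphisms of positive
entropy, Sarig \cite{Sarig} showed that there are at most countably many ergodic ones, and Buzzi,
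Crovisier and Sarig \cite{BCS1} showed that there are finitely many. Their proof uses
homoclinic classes of periodic orbits and a coding by countable Markov shifts. In higher dimensions, Ben Ovadia
\cite{BenOvadia} obtained countability of the hyperbolic ones, and Buzzi \cite{Buzzi09} proposed a condition,
entropy-hyperbolicity, under which finiteness should hold. Over a general base there are no periodic orbits,
and the results we know for random diffeomorphisms or expanding maps assume some form of hyperbolicity or expansion
(see \cite{KiferLiu}).

Our hypothesis is a relative form of Buzzi's condition. Put
$\dist_{z,n}(x,y)=\max_{0\le i\le n}|f_z^ix-f_z^iy|$, and for $K\subset M$ let
$$
p_n(z,\delta,K)=\sup_E\sum_{x\in E}e^{S_n\phi(z,x)},
$$
where $E$ ranges over subsets of $K$ whose distinct points satisfy $\dist_{z,n}(x,y)>\delta$.
For a $C^r$ map $\gamma$ on $[0,1]^k$, let $\|\gamma\|_r=\max_{1\le j\le r}\sup\|D^j\gamma\|$.
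Let $p_n^{k,r}(z,\delta)$ be the supremum of $p_n(z,\delta,\gamma([0,1]^k))$ over all $C^r$ maps
$\gamma\colon[0,1]^k\to M$ with $\|\gamma\|_r\le1$. The \emph{$k$-dimensional pressure} is
$$
P_k(T)=\inf_r\,\sup_{\delta>0}\,\esssup_{z}\,\limsup_{n\to\infty}\frac1n\log p_n^{k,r}(z,\delta).
$$
We define $P_k(T^{-1})$ in the same way, with the same potential. Since $[0,1]^0$ is a point, $P_0$ is just the largest
growth rate of the sums $S_n\phi$.

We also need a notion of multiplicity. The \emph{relative Pinsker factor} of an ergodic $\mu\in\MM$ is the largest
factor of $(T,\mu)$ that contains $Z$ and has zero entropy relative to $Z$. By Rokhlin's skew product theorem,
its fibres over $Z$ are either non-atomic or consist of a fixed finite number of atoms. The \emph{multiplicity} of $\mu$ is
$\infty$ in the first case and the number of atoms in the second. Thus finite multiplicity means that $(T,\mu)$ has
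completely positive entropy relative to a finite-to-one extension of the base.

\begin{thm}\label{thm:main}
Let $T$ be a smooth random diffeomorphism of a manifold of dimension $d$ and let $\phi$ be a potential.
Suppose that for some $1\le u\le d-1$,
\begin{equation}\label{eq:hyp}
P_{u-1}(T)<P\quad\text{and}\quad P_{d-u-1}(T^{-1})<P.
\end{equation}
Then the set of ergodic relative equilibrium states is non-empty and finite. Each of them has finite multiplicity,
and has $u$ positive and $d-u$ negative Lyapunov exponents.
\end{thm}

On a surface, the hypothesis only excludes states of zero entropy.

\begin{cor}\label{cor:surface}
Let $M$ be a surface. Unless some relative equilibrium state has zero relative entropy, the conclusions of
Theorem \ref{thm:main} hold with $u=1$. In particular, if $h(\mu)>0$ for some $\mu\in\MM$, then there are finitely
many ergodic measures of relative maximal entropy.
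\end{cor}

When $Z$ is a point and $\phi=0$, the numbers $P_k(f)$ are Buzzi's uniform dimensional entropies. Let $d_u(f)$ be the least
$k$ with $P_k(f)=h_{\mathrm{top}}(f)$. Buzzi calls $f$ \emph{entropy-hyperbolic} if $d_u(f)+d_u(f^{-1})=d$.

\begin{cor}\label{cor:buzzi}
An entropy-hyperbolic $C^\infty$ diffeomorphism of a compact manifold has finitely many ergodic measures of maximal entropy.
\end{cor}

For $d=2$ this is the finiteness theorem of \cite{BCS1}. To our knowledge it is new for $d\ge3$, and
Corollary \ref{cor:surface} is new for general bases. We do not give a criterion for uniqueness, or a description of the count by
transfer operators like the one in \cite{AHQ}.

\section{Examples}

We take $\phi=0$ throughout this section. Given finitely many $C^\infty$ diffeomorphisms of a surface,
Corollary \ref{cor:surface} applies to their compositions along any stationary ergodic sequence for which
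the relative entropy is positive. It also applies to a $C^\infty$ diffeomorphism
$(t,x)\mapsto(t+\alpha,f_t(x))$ of $\TT^k\times M$, where $M$ is a surface and the rotation is minimal.
The base is uniquely ergodic with zero entropy, so if this map has positive topological entropy, it has finitely many ergodic measures of
maximal entropy. Every invariant measure here has a zero exponent along the base, so the coding theorems for
hyperbolic measures do not apply.

For an example in dimension three, let $A\in SL(3,\Z)$ have eigenvalues with
$|\lambda_1|\ge|\lambda_2|>1>|\lambda_3|$. Suppose each $f_z\colon\TT^3\to\TT^3$ is homotopic to $A$, and that
$$
L:=\sup_{z,x}\|Df_z(x)\|<|\lambda_1\lambda_2|
$$
in some Riemannian metric. The $f_z$ have lifts to $\R^3$ at uniformly bounded distance from $A$. The usual series for the
Franks semiconjugacy therefore gives an equicontinuous family of surjections $H_z$ with $H_{\sigma z}f_z=AH_z$.
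Pulling back separated sets shows that $P\ge\log|\lambda_1\lambda_2|$. On the other hand, a curve with $\|\gamma\|_r\le1$
contains $O(L^n/\delta)$ separated points, so $P_1(T)\le\log L<P$. As $P_0(T^{-1})=0$, Theorem \ref{thm:main} applies with $u=2$.
No invariant splitting or cone field has been assumed.

Multiplicities greater than one occur. Let $A$ be a hyperbolic automorphism of $\TT^2$, let $e\colon Z\to\Z/2$ be measurable, and put
$f_z(x,i)=(Ax,i+e(z))$ on $\TT^2\times\Z/2$. The measures of relative maximal entropy are the products of Haar measure with the
invariant lifts of $\nu$ to $Z\times\Z/2$. There are two ergodic ones of multiplicity one if $e$ is a coboundary, and one of
multiplicity two otherwise.

Some hypothesis like \eqref{eq:hyp} is needed. The map $A\times\mathrm{id}$ on $\TT^2\times\TT$ has uncountably many ergodic measures of
maximal entropy, and here $P_1(T)=P_1(T^{-1})=P$. Nor can $C^\infty$ be replaced by a fixed $C^r$, since even existence then
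fails \cite{Buzzi14}.

\section{Background}

Fix $\Lambda\ge1$ such that every $f_z^{\pm1}$ is $e^\Lambda$-Lipschitz. Counting separated sets gives
\begin{equation}\label{eq:crude}
p_n(z,\delta,M)\le C\delta^{-d}e^{n(d\Lambda+\|\phi\|_\infty)}\qquad(0<\delta\le1).
\end{equation}
The functions $p_n$ and $p_n^{k,r}$ are measurable in $z$, since the suprema defining them may be taken over countable dense sets.

We write $\mu_z$ for the conditional measures of $\mu\in\MM$ on $M$. For a finite partition $\PP$ of $M$, let
$\PP^n_z=\bigvee_{i=0}^{n-1}(f_z^i)^{-1}\PP$. Then
$$
h(\mu,\PP)=\inf_n\frac1n\int H_{\mu_z}(\PP_z^n)\,d\nu(z)\quad\text{and}\quad h(\mu)=\sup_\PP h(\mu,\PP).
$$
We use the standard properties of relative entropy (see \cite{KiferLiu}). It is unchanged when $T$ is inverted, it is the
integral of its values on ergodic components, it is subadditive over joinings, and it is additive along a chain of factors.
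In particular, almost every ergodic component of a relative equilibrium state is a relative equilibrium state.

We give $\MM$ the weakest topology for which $\mu\mapsto\int g\,d\mu$ is continuous for every bounded measurable $g$
that is continuous in $x$. Then $\MM$ is compact. The measure of a set is continuous at any $\mu$ for which the
fibrewise boundary of the set is null \cite{Arnold,Crauel}.

\begin{thm}[Relative variational principle \cite{LW,Bog,Kifer}]\label{thm:VP}
For $\nu$-a.e.\ $z$,
$$
P=\sup_{\delta>0}\,\limsup_{n\to\infty}\frac1n\log p_n(z,\delta,M).
$$
\end{thm}

\begin{thm}[Bogensch\"utz \cite{Bog}, Zhu \cite{Zhu}]\label{thm:local}
Let $\mu\in\MM$ be ergodic and let $\PP$ be a finite partition of $M$. For $\mu$-a.e.\ $(z,x)$,
\begin{align*}
h(\mu,\PP)&=\lim_{n\to\infty}-\tfrac1n\log\mu_z(\PP^n_z(x)),\\
h(\mu)&=\lim_{\delta\to0}\liminf_{n\to\infty}-\tfrac1n\log\mu_z\{y\colon\dist_{z,n}(x,y)\le\delta\}.
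\end{align*}
\end{thm}

For $w=(z,x)$, write $D^n_w=Df^n_z(x)$. Let $E^s(w)$ be the space of vectors that decay exponentially under $D^n_w$ as
$n\to\infty$, and let $E^u(w)$ be the space of those that do so as $n\to-\infty$. By the multiplicative ergodic theorem
\cite{Arnold}, for ergodic $\mu$ and almost every $w$, the spaces $E^u(w)$ and $E^s(w)$ are the sums of the Oseledets spaces with
positive and with negative exponents respectively. The sum $E^{cs}(w)$ of those with non-positive exponents is a complement of $E^u(w)$, and
\begin{equation}\label{eq:cs}
\limsup_{n\to\infty}\tfrac1n\log\|D^n_w|_{E^{cs}(w)}\|\le0.
\end{equation}

We write $s_j(X)$ for the $j$th largest singular value of a linear map $X$, with $s_j(X)=0$ if $j$ exceeds the rank.
Recall that $s_j(XY)\le s_j(X)\|Y\|$ and $s_j(X+Y)\le s_j(X)+\|Y\|$.

Say that a semi-algebraic set has \emph{complexity} at most $\Delta$ if it is a Boolean combination of at most $\Delta$
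polynomial inequalities of degree at most $\Delta$. By the Tarski--Seidenberg theorem, sets defined by a fixed first-order
formula have complexity bounded independently of the parameters in the formula. The boundary of a semi-algebraic subset of $\R^k$
has dimension less than $k$.

\begin{thm}[Yomdin \cite{Yomdin87}, Gromov \cite{Gromov}; see \cite{Burguet08,PW}]\label{thm:alg}
Given $n$, $r$ and $\Delta$, there is $C$ such that every compact semi-algebraic set $S\subset[-1,1]^n$ of dimension at most $k$
and complexity at most $\Delta$ is the union of the images of at most $C$ maps $\psi\colon[0,1]^k\to S$ of class $C^r$ with
$\|\psi\|_r\le1$.
\end{thm}

This is often stated for open cubes. Applying that version with $r+1$ in place of $r$ gives maps that extend to the closed cubes.

Finally, to \emph{subdivide} a map on $[0,1]^k$ by a factor $b\ge1$ is to precompose it with the $\lceil b\rceil^k\le(2b)^k$
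homotheties onto the cubes of the grid of side $1/\lceil b\rceil$. This divides the $j$th derivative by at least $b^j$.

\section{Proofs}

The proof has two halves. The first, ending in Theorem \ref{thm:block}, finds one set $\Gamma$ with uniform hyperbolic
estimates to which every ergodic relative equilibrium state gives mass at least $\frac12$. We follow orbits by small parametrized
pieces of $M$ and count the pieces. If the derivative on $E^u$ fails to expand $u$ directions for a long time, then the parametrization
nearly has rank less than $u$ at the orbit. During that time the count is governed by $P_{u-1}$ instead of $P$, so such times must be rare.

In the second half, we cut $\Gamma$ into finitely many cells, which play the part of the alphabet of a shift of finite type. If two
different states visited the same cell at the same time, we could splice their orbits at random and obtain a measure exceeding the pressure.

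Several of the ideas are borrowed. For a single surface diffeomorphism, the use of Yomdin theory to show that stretches without
expansion carry no entropy is due to Buzzi, Crovisier and Sarig \cite{BCS2} and was developed by Burguet \cite{Burguet24}.
Uniform Pesin blocks are deduced from this in \cite{BCS3}. Lemma \ref{lem:yomdin} is Yomdin's estimate \cite{Yomdin87}, and
Lemma \ref{lem:sard} is a variant of his quantitative Sard theorem \cite{Yomdin83}. Lemma \ref{lem:exist} follows the deterministic
argument \cite{Newhouse,Buzzi97}, and Lemma \ref{lem:shadow} is a form of Katok's shadowing lemma \cite{Katok}.
The splicing argument adapts those of \cite{PQS,AAY}.

Given $r\ge2$ and $0<\delta\le\frac12$, a \emph{patch} is a $C^r$ map $\gamma\colon[0,1]^d\to M$ with $\|\gamma\|_r\le\delta$. It need not
be injective or an immersion. Finitely many patches cover $M$. An \emph{$n$-refinement} of $\gamma$ over $z$ is a $C^r$ map
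$\psi\colon[0,1]^d\to[0,1]^d$ with $\|D\psi\|\le1$ such that $f^n_z\gamma\psi$ is a patch and
$\|D(f_z^i\gamma\psi)\|\le\delta$ for $0\le i\le n$. Its \emph{weight} is
$$
\wt(\psi)=\sup_te^{S_n\phi(z,\gamma\psi(t))}.
$$
If $\psi'$ is an $n'$-refinement of $f^n_z\gamma\psi$ over $\sigma^nz$, then $\psi\psi'$ is an $(n+n')$-refinement of $\gamma$ and
$\wt(\psi\psi')\le\wt(\psi)\wt(\psi')$. A family of maps \emph{covers} a set if their images do.

\begin{lem}\label{lem:yomdin}
Let $\epsilon>0$. For every sufficiently large $r$ there are $\delta_0>0$ and $C$ such that the following holds for $\delta\le\delta_0$.
For all $z\in Z$, $y\in M$, $n\ge1$ and every patch $\gamma$, the set $\{t\colon\dist_{z,n}(\gamma(t),y)\le\delta\}$ is covered by at most
$Ce^{\epsilon n}$ $n$-refinements of $\gamma$ over $z$.
\end{lem}

\begin{proof}
Let $C_r$ denote constants that depend only on $r$ and the dimensions. Let $g$ be a composition of at most $n_0$ of the maps $f_z$,
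extended to a neighbourhood of $M$ by the nearest-point retraction. The derivative $D^r(g\gamma)$ is the sum of $Dg\,D^r\gamma$ and terms
containing at least two derivatives of $\gamma$ as factors. So $\|D^r(g\gamma)\|\le2e^{\Lambda n_0}\delta$ once $\delta$ is small in terms of $r$ and $n_0$.

Subdivide by the factor $(2e^{\Lambda n_0})^{1/r}$, and let $c$ be one of the resulting reparametrizations of $g\gamma$. Then $\|D^rc\|\le\delta$.
If $Q$ is the Taylor polynomial of $c$ of degree $r-1$ at $0$, then $|c-Q|$ and $\|c-Q\|_r$ are at most $C_r\delta$. Given $y'\in M$, the set
$\{|c-y'|\le\delta\}$ lies in $S=\{|Q-y'|\le(C_r+1)\delta\}$. Apply Theorem \ref{thm:alg} to the graph of $(Q-y')/((C_r+1)\delta)$ over $S$.
This covers $S$ by $C_r$ maps $\psi$ with $\|\psi\|_r\le1$ and $\|Q\psi\|_r\le C_r\delta$, and hence $\|c\psi\|_r\le C_r\delta$. A subdivision by the factor
$C_r$ turns the maps $c\psi$ into patches.

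We have covered $\{|g\gamma-y'|\le\delta\}$ by at most $C_re^{d\Lambda n_0/r}$ maps $\psi$ for which $\|D\psi\|\le1$ and $g\gamma\psi$ is a patch.
Take $r\ge2d\Lambda/\epsilon$, and then $n_0$ so large that this number is at most $e^{\epsilon n_0}$. Repeat the construction
$\lceil n/n_0\rceil$ times, with $y'$ on the orbit of $y$. The composed maps $\psi$ satisfy $\|D(f^i_z\gamma\psi)\|\le e^{\Lambda n_0}\delta$ for all
$0\le i\le n$. A last subdivision by the factor $e^{\Lambda n_0}$ makes them $n$-refinements.
\end{proof}

The next lemma says that points where a parametrization nearly has rank at most $j$ lie close to a small number of $j$-dimensional disks.

\begin{lem}\label{lem:sard}
For $0\le j\le k$ and $r\ge2$ there is $C\ge1$ with the following property. Let $\gamma\colon[0,1]^k\to M$ satisfy $\|\gamma\|_r\le1$ and let $0<\rho\le1$.
There are at most $C\rho^{-k^2/r}$ maps $\gamma'\colon[0,1]^j\to M$ with $\|\gamma'\|_r\le1$ such that every point $\gamma(t)$ with
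$s_{j+1}(D\gamma(t))\le\rho$ lies within $C\rho$ of the image of one of them.
\end{lem}

\begin{proof}
We use induction on $k$. If $k=j$, take $\gamma'=\gamma$. Suppose that $k>j$. Subdividing by the factor $\rho^{-1/r}$ produces at most $2^k\rho^{-k/r}$
maps and does not increase singular values. We treat each separately, so we assume that $\|D^r\gamma\|\le\rho$. The Taylor polynomial
$Q$ of degree $r-1$ then satisfies $|\gamma-Q|\le C_1\rho$ and $\|D\gamma-DQ\|\le C_1\rho$. Put $\rho'=(C_1+2)\rho$.

For $1\le i\le k$, let $U_i$ be the set of $t\in(0,1)^k$ such that $s_{j+1}(DQ(t))<\rho'$ and there is $v\in\R^k$ with
\begin{equation}\label{eq:field}
v_i=1,\qquad|v|<2\sqrt k,\qquad|DQ(t)v|<2\sqrt k\,\rho'.
\end{equation}
Each $U_i$ is open and semi-algebraic. Let $Y$ be the union of the boundaries of the $U_i$ and the boundary of the cube. It is a compact
semi-algebraic set of bounded complexity and of dimension at most $k-1$.

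Let $t$ be an interior point of the cube with $s_{j+1}(D\gamma(t))\le\rho$. Then $s_k(DQ(t))\le s_{j+1}(DQ(t))<\rho'$, so some unit vector $v$ has
$|DQ(t)v|<\rho'$. Dividing $v$ by a coordinate of largest modulus shows that $t\in U_i$ for some $i$. Conditions \eqref{eq:field} are convex in $v$
and open in $t$, so a partition of unity gives a smooth vector field on $U_i$ that satisfies them. Follow this field from $t$.
The $i$th coordinate grows at unit speed and the velocity is bounded, so within time $1$ the solution converges to a point $t'\in\partial U_i$.
We have $|Q(t')-Q(t)|\le2\sqrt k\rho'$ and $s_{j+1}(DQ(t'))\le\rho'$. Hence
$$
t'\in Y,\qquad|\gamma(t')-\gamma(t)|\le C_2\rho,\qquad s_{j+1}(D\gamma(t'))\le C_2\rho.
$$
If $t$ is on the boundary of the cube, the same holds with $t'=t$.

By Theorem \ref{thm:alg}, $Y$ is covered by a bounded number of maps $\psi$ on $[0,1]^{k-1}$ with $\|\psi\|_r\le1$. After a subdivision by a bounded factor,
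$\|\gamma\psi\|_r\le1$, and $s_{j+1}(D(\gamma\psi))\le\rho$ at any preimage of $t'$. Apply the inductive hypothesis to the maps $\gamma\psi$.
The total count is as stated, because $k+(k-1)^2\le k^2$.
\end{proof}

We turn counts of pieces into bounds on entropy as follows.

\begin{lem}\label{lem:count}
Let $\mu\in\MM$ be ergodic and let $b<h(\mu)$. The following holds for $\nu$-a.e.\ $z$. Suppose that for each large $n$, $\CC_n$ is a family of
at most $e^{bn}$ $C^1$ maps $\gamma\colon[0,1]^d\to M$ with $\|D(f_z^i\gamma)\|\le1$ for $0\le i\le n$. Then $\mu_z$-a.e.\ $x$ is covered by $\CC_n$ for only
finitely many $n$.
\end{lem}

\begin{proof}
Fix $b<b'<h(\mu)$. Let $G_j$ be the set of $x$ such that $\mu_z\{y\colon\dist_{z,n}(x,y)\le1/j\}\le e^{-b'n}$ for all $n\ge j$. By Theorem \ref{thm:local},
$\bigcup_jG_j$ has full $\mu_z$-measure for a.e.\ $z$. The image of a member of $\CC_n$ is a union of $O(j^d)$ sets of $\dist_{z,n}$-diameter at most $1/j$.
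So the part of $G_j$ covered by $\CC_n$ has measure $O(j^de^{(b-b')n})$, and the Borel--Cantelli lemma applies.
\end{proof}

\begin{lem}\label{lem:exist}
Every smooth random diffeomorphism has an ergodic relative equilibrium state for every potential.
\end{lem}

\begin{proof}
Given $\epsilon>0$, take $r$ and $\delta$ from Lemma \ref{lem:yomdin}, and let $\PP$ be a finite partition into sets of diameter at most $\delta$.
Let $\mu$ be ergodic. By Theorem \ref{thm:local}, for almost every $(z,x)$ and all large $n$, the point $x$ lies in one of the atoms of $\PP_z^{n+1}$ of
$\mu_z$-measure at least $e^{-n(h(\mu,\PP)+\epsilon)}$. Each atom has $\dist_{z,n}$-diameter at most $\delta$. Applying Lemma \ref{lem:yomdin} to these atoms
and to a finite cover of $M$ by patches, and then Lemma \ref{lem:count}, we obtain
$$
h(\mu)\le h(\mu,\PP)+3\epsilon.
$$
By ergodic decomposition this holds for all $\mu\in\MM$.

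Given $\mu_0\in\MM$, choose $\PP$ with $\mu_0(Z\times\partial\PP)=0$. The function $h(\cdot,\PP)$ is the infimum, over $n$ and over finite partitions $\mathcal Z$ of $Z$, of
$\frac1nH_\mu(\bigvee_{i<n}T^{-i}\PP\mid\mathcal Z)$. Each of these is continuous at $\mu_0$. So $\limsup_{\mu\to\mu_0}h(\mu)\le h(\mu_0)+3\epsilon$, and $h$ is upper
semi-continuous. By compactness there is a relative equilibrium state, and we pass to an ergodic component.
\end{proof}

The next lemma is the main estimate. It says that the parameters at which $u$ directions are not expanded can be covered at an exponentially smaller cost.

\begin{lem}\label{lem:families}
Suppose that $P':=P_{u-1}(T)<P$, and let
$$
0<\epsilon<\tau\le\frac{P-P'}{2d+1}.
$$
There are $r$, $\delta$, an integer $m\ge1$ and a bounded measurable function $b$ on $Z$ with $\int b\,d\nu\le m(P+(d+7)\epsilon)$, such that for every $z$ and every patch $\gamma$ there are
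finite families $\Psi_0$ and $\Psi_1$ of $m$-refinements of $\gamma$ over $z$ with these properties:
\begin{enumerate}
\item[(a)] $\|D\psi\|\le e^{-\epsilon m}$ for every $\psi$ in either family;
\item[(b)] $\Psi_0$ covers $[0,1]^d$, and $\Psi_1$ covers the set of $t$ such that
$$
s_u\big(D(f_z^i\gamma)(t)\big)\le2e^{\tau m}\quad\text{for all }0\le i\le m;
$$
\item[(c)] $\sum_{\psi\in\Psi_0}\wt(\psi)+e^{\tau m}\sum_{\psi\in\Psi_1}\wt(\psi)\le e^{b(z)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $r$ so large that Lemma \ref{lem:yomdin} applies, that $d^2\Lambda/r\le\epsilon$, and that for every $\delta'>0$,
$$
\limsup_{n\to\infty}\tfrac1n\log p_n^{u-1,r}(z,\delta')<P'+\epsilon\quad\text{for a.e.\ }z.
$$
Choose $\delta\le\min(\delta_0,\frac12)$ so that $|\phi(z,x)-\phi(z,y)|\le\epsilon$ whenever $|x-y|\le(1+\sqrt d)\delta$. We first work with a block length $N$, to be fixed below.
The constants $C$ do not depend on $N$, $z$ or $\gamma$.

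Let $K\subset M$, and let $E$ be a maximal $\delta/2$-separated subset of $K$ for $\dist_{z,N}$. A point within $\delta/2$ of $K$ in this metric is within $\delta$ of some
$y\in E$. Apply Lemma \ref{lem:yomdin} to each $y\in E$, and discard the refinements that miss the set to be covered. Each remaining one has weight at most
$e^{\epsilon N+S_N\phi(z,y)}$. So the parameters $t$ for which $\gamma(t)$ is within $\delta/2$ of $K$ in $\dist_{z,N}$ are covered by $N$-refinements of total weight at most
\begin{equation}\label{eq:near}
Ce^{2\epsilon N}p_N(z,\delta/2,K).
\end{equation}

Let $C_*$ be the constant of Lemma \ref{lem:sard} for $k=d$ and $j=u-1$, and put $\rho=\delta e^{-\Lambda N}/(2C_*)$. That lemma gives at most
$C_*\rho^{-d^2/r}\le Ce^{\epsilon N}$ disks of dimension $u-1$. If $s_u(D\gamma(t))\le\rho$, then $\gamma(t)$ is within $C_*\rho$ of one of them, and hence within $\delta/2$
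of it in $\dist_{z,N}$. By \eqref{eq:near}, these parameters are covered with total weight at most $Ce^{3\epsilon N}p_N^{u-1,r}(z,\delta/2)$.

Let $a(z)$ be the largest of the three numbers
$$
0,\qquad\log p_N(z,\delta/2,M)-N(P+\epsilon),\qquad\log p_N^{u-1,r}(z,\delta/2)-N(P'+\epsilon).
$$
For a.e.\ $z$ we have $a(z)=0$ when $N$ is large, by Theorem \ref{thm:VP} and the choice of $r$. Also $a/N$ is uniformly bounded, by \eqref{eq:crude}.
Fix $N$ so large that $\int a\,d\nu\le\epsilon N$ and the constants $C$ above are at most $e^{\epsilon N}$. Then every patch $\gamma$ has two families of $N$-refinements over $z$:
\begin{itemize}
\item one covers $[0,1]^d$ and has total weight at most $e^{N(P+5\epsilon)+a(z)}$;
\item the other covers $\{s_u(D\gamma)\le\rho\}$ and has total weight at most $e^{N(P'+5\epsilon)+a(z)}$.
\end{itemize}

Now choose a multiple $m$ of $N$ so large that $2e^{-\tau m}\le\rho$ and $2^{d+1}\le e^{\epsilon m}$. Put $a_m(z)=\sum_{0\le i<m/N}a(\sigma^{iN}z)$.
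To form $\Psi_0$, subdivide by the factor $e^{\epsilon m}$ and then apply the first construction $m/N$ times. To form $\Psi_1$, subdivide by the factor $e^{2\tau m}$
and then apply the second construction $m/N$ times. Property (a) comes from the initial subdivisions.

Let $t$ be as in (b). After the initial subdivision, the $u$th singular value at the corresponding parameter is at most $2e^{-\tau m}\le\rho$ at all times $0\le i\le m$.
Later reparametrizations have $\|D\psi\|\le1$ and so preserve this bound. The parameter is therefore covered at each of the $m/N$ steps, which proves (b).

The total weights of $\Psi_0$ and $\Psi_1$ are at most
$$
2^de^{m(P+(d+5)\epsilon)+a_m(z)}\quad\text{and}\quad2^de^{m(P'+2d\tau+5\epsilon)+a_m(z)}.
$$
Since $P'+(2d+1)\tau\le P$, property (c) holds with $b=m(P+(d+6)\epsilon)+a_m$.
\end{proof}

\begin{lem}\label{lem:loss}
In the setting of Lemma \ref{lem:families}, let $\mu\in\MM$ be ergodic and let
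$$
A=\{w\colon s_u(D^i_w|_{E^u(w)})\le e^{\tau m}\text{ for all }0\le i\le m\}.
$$
Then $h(\mu)+\int\phi\,d\mu+\tau\mu(A)\le P+(d+7)\epsilon$.
\end{lem}

\begin{proof}
Fix a finite cover of $M$ by patches, and fix $z$. A \emph{branch} of length $\ell$ consists of a patch $\gamma_0$ from the cover and maps $\psi_1,\ldots,\psi_\ell$,
where $\psi_{i+1}$ is taken from one of the two families that Lemma \ref{lem:families} assigns to
$$
\gamma_i=f_z^{im}\gamma_0\psi_1\cdots\psi_i
$$
over $\sigma^{im}z$. Give $\psi_{i+1}$ the mass $\wt(\psi_{i+1})e^{-b(\sigma^{im}z)}$ if it is taken from $\Psi_0$, and $e^{\tau m}$ times this if it is taken from $\Psi_1$.
The mass of a branch is the product of the masses of its maps. By (c), the branches of length $\ell$ from a given $\gamma_0$ have total mass at most $1$.

Let $w=(z,x)$ satisfy the multiplicative ergodic theorem. Choose $\gamma_0$ and $t_0$ with $\gamma_0(t_0)=x$. Inductively choose $\psi_{i+1}$ and $t_{i+1}$ with
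$\psi_{i+1}(t_{i+1})=t_i$, using $\Psi_1$ whenever it covers $t_i$ and $\Psi_0$ otherwise. We claim that for all large $i$, the family $\Psi_1$ is used whenever $T^{im}w\in A$.

Write $D\gamma_i(t_i)=D^{im}_wX_i$, where $X_i$ is the derivative of $\gamma_0\psi_1\cdots\psi_i$ at $t_i$. By (a), $\|X_i\|\le e^{-\epsilon im}$. Split $X_i$ according to
$E^u(w)\oplus E^{cs}(w)$ and apply $D^{im}_w$. This gives $D\gamma_i(t_i)=B_i+B_i'$, where $B_i$ takes values in $E^u(T^{im}w)$, and $\|B_i'\|\to0$ by \eqref{eq:cs}.
Since $\|D\gamma_i\|\le\frac12$, for large $i$ we have $\|B_i\|\le1$ and $\|B_i'\|\le e^{-\Lambda m}$. If also $w'=T^{im}w\in A$, then for $0\le j\le m$,
$$
s_u\big(D^j_{w'}D\gamma_i(t_i)\big)\le s_u\big(D^j_{w'}|_{E^u(w')}\big)+1\le2e^{\tau m}.
$$
The claim now follows from (b).

Put $\Theta=S_m\phi-b+\tau m\mathbf 1_A$. By the claim, the branch of length $\ell$ chosen for $x$ has mass at least
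$$
\exp\Big(\sum_{i<\ell}\Theta(T^{im}w)-O_w(1)\Big).
$$
We have $\int\Theta\,d\mu\ge-m\beta$, where $\beta=P+(d+7)\epsilon-\int\phi\,d\mu-\tau\mu(A)$. By the ergodic theorem for $T^m$, the averages
$\frac1\ell\sum_{i<\ell}\Theta(T^{im}w)$ have limit at least $-m\beta$ on a set of positive $\mu$-measure.

Given $\epsilon'>0$, let $\CC_{\ell m}$ consist of the maps $\gamma_0\psi_1\cdots\psi_\ell$ from branches of mass at least $e^{-\ell m(\beta+\epsilon')}$. It has
$O(e^{\ell m(\beta+\epsilon')})$ members. For $(z,x)$ in the above set of positive measure, it covers $x$ for all large $\ell$.
Lemma \ref{lem:count} gives $h(\mu)\le\beta+2\epsilon'$, and we let $\epsilon'\to0$.
\end{proof}

Let $\Gamma(\chi,\kappa,C)$ be the set of $w=(z,x)$ such that $T_xM=E^u(w)\oplus E^s(w)$, $\dim E^u(w)=u$, and the projections $\pi^u,\pi^s$ of this splitting satisfy
\begin{equation}\label{eq:pesin}
\|D^n_{T^aw}\pi^s_{T^aw}\|\le Ce^{-\chi n+\kappa|a|},\qquad\|D^{-n}_{T^aw}\pi^u_{T^aw}\|\le Ce^{-\chi n+\kappa|a|}
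\end{equation}
for all $a\in\Z$ and $n\ge0$. If $Z'\to Z$ is an invertible ergodic extension, we regard $f$ and $\phi$ as defined over $Z'$ by composition with the factor map.

\begin{thm}\label{thm:block}
Assume \eqref{eq:hyp}. There is $\chi>0$ such that for every $\kappa>0$ there are $C\ge1$ and $\epsilon>0$ with the following property. Every ergodic $\mu\in\MM$ with
$h(\mu)+\int\phi\,d\mu\ge P-\epsilon$ has $u$ positive and $d-u$ negative exponents, and satisfies $\mu(\Gamma(\chi,\kappa,C))\ge\frac12$. The same constants work over every invertible ergodic extension of $Z$.
\end{thm}

\begin{proof}
Choose $\tau>0$ small enough for Lemma \ref{lem:families} to apply both to $(T,u)$ and to $(T^{-1},d-u)$. Let $\theta\in(0,1)$ be small, and take $\epsilon$ with
$(d+8)\epsilon=\tau\theta/8$. Lemma \ref{lem:loss} gives a set $A$ for $T$ and a set $A'$ for $T^{-1}$, each of $\mu$-measure at most $\theta/8$.
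Let $m$ be the larger of the two block lengths.

If $\dim E^u<u$, then $\mu(A)=1$. So $\dim E^u\ge u$, and likewise $\dim E^s\ge d-u$. Both inequalities must be equalities. Consequently
$c_n(w):=s_u(D^n_w|_{E^u(w)})$ is the least expansion on $E^u(w)$, and $c_{n+n'}(w)\ge c_n(w)c_{n'}(T^nw)$.

If $w\notin A$, there is $1\le i\le m$ with $c_i(w)\ge e^{\tau i}$. Cut the time interval $[0,n)$ from the left, using such a step whenever the current point is outside $A$
and at least $m$ units of time remain. Otherwise use a single step, for which $c_1\ge e^{-\Lambda}$. This gives
$$
\log c_n(w)\ge\tau n-(\Lambda+\tau)\big(m+\#\{0\le i<n\colon T^iw\in A\}\big).
$$
The analogous bound holds for $T^{-1}$, $E^s$ and $A'$.

Apply the maximal ergodic inequality to $\mathbf 1_{A\cup A'}$ in both directions of time. On a set of measure at least $\frac12$, we have
$\#\{|i|\le n\colon T^iw\in A\cup A'\}\le2\theta(n+1)$ for all $n\ge0$. For such $w$, all $a\in\Z$ and all $n\ge0$,
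$$
\max\big(\|D^n_{T^aw}|_{E^s}\|,\|D^{-n}_{T^aw}|_{E^u}\|\big)\le C_0e^{-\tau n+\kappa_0(|a|+n)},
$$
where $\kappa_0=2\theta(\Lambda+\tau)$ and $C_0=e^{(\Lambda+\tau)(m+2)}$. We take $\theta$ so small that $\kappa_0\le\tau/4$.

It remains to bound the projections. Let $v\in E^u$ and $v'\in E^s$ be unit vectors at $T^aw$, and put $n=\lceil(2/\tau)(\kappa_0|a|+\log2C_0)\rceil$.
The last display gives $|D^n_{T^aw}v|\ge2$ and $|D^n_{T^aw}v'|\le\frac12$, so $|v-v'|\ge e^{-\Lambda n}$. Both projections at $T^aw$ therefore have norm at most
$2e^{\Lambda n}=O(e^{2\Lambda\kappa_0|a|/\tau})$. Thus \eqref{eq:pesin} holds with $\chi=\tau/2$, provided $\theta$ is so small that $\kappa_0(1+2\Lambda/\tau)\le\kappa$.

Passing to an extension of $Z$ only composes $p_n$ and $p_n^{k,r}$ with the factor map. By Theorem \ref{thm:VP} it does not change $P$. So every constant above can be kept.
\end{proof}

When $Z$ is a point and $\phi=0$, this says that entropy-hyperbolic diffeomorphisms are strongly positively recurrent in the sense of \cite{BCS3}.

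From now on we assume \eqref{eq:hyp} and fix $\Gamma=\Gamma(\chi,\chi/2,C)$ as in Theorem \ref{thm:block}. We regard $\pi^u_w$ and $\pi^s_w$ as operators on the ambient Euclidean space that
vanish on the normal space to $M$. Two points $w=(z,x)$ and $w'=(z,x')$ of $\Gamma$ are \emph{$\eta$-close} if $|x-x'|\le\eta$ and $\|\pi^u_w-\pi^u_{w'}\|\le\eta$.
An \emph{orbit over $z$} is a sequence $(x_n)_{n\in\Z}$ with $x_{n+1}=f_{\sigma^nz}(x_n)$.

\begin{lem}\label{lem:shadow}
There are $\delta_1>0$, $C_1\ge1$ and $n_1\ge2$ such that the following holds for $\eta\le\delta_1/C_1$. Let $(t_j)_{j\in\Z}$ be integers with $t_{j+1}-t_j\ge n_1$, and put
$\ell(n)=\min_j|n-t_j|$. Let $x^j$, $j\in\Z$, be orbits over $z$ such that, for each $j$, the points $(\sigma^{t_j}z,x^{j-1}_{t_j})$ and $(\sigma^{t_j}z,x^j_{t_j})$ lie in $\Gamma$ and are $\eta$-close.
Put $y_n=x^j_n$ for $t_j\le n<t_{j+1}$. Then there is an orbit $\tilde x$ over $z$ with
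$$
|\tilde x_n-y_n|\le C_1\eta e^{-\chi\ell(n)/2}\quad\text{for all }n.
$$
It is the only orbit over $z$ with $|\tilde x_n-y_n|\le\delta_1e^{-\chi\ell(n)/2}$ for all $n$, and it depends measurably on the data.
\end{lem}

\begin{proof}
Let $\pi_n^u,\pi^s_n$ be the projections at $(\sigma^nz,y_n)$. At time $t_j$, let $\bar\pi^u,\bar\pi^s$ be those of the incoming orbit $x^{j-1}$, and put
$$
V_j=\pi^u_{t_j}\bar\pi^u+\pi^s_{t_j}\bar\pi^s.
$$
On the incoming tangent space, $V_j$ differs from the inclusion by $O(\eta)$. For small $\eta$ it therefore maps the incoming splitting isomorphically onto the outgoing one, and changes lengths by a factor of at most $2$.
Define $A_n=V_jDf_{\sigma^nz}(y_n)$ if $n+1=t_j$, and $A_n=Df_{\sigma^nz}(y_n)$ otherwise. These maps preserve the splittings. Put
$$
G(n,k)=\begin{cases}A_{n-1}\cdots A_k\pi^s_k&\text{if }n\ge k,\\-(A_{k-1}\cdots A_n)^{-1}\pi^u_k&\text{if }n<k.\end{cases}
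$$
Cut this product at the times $t_j$. The part starting at $k$ is estimated by \eqref{eq:pesin}, based at the $t_j$ nearest to $k$. Each later part starts in $\Gamma$, and contributes at most $2Ce^{-\chi i}$ if it has length $i$.
There are at most $1+|n-k|/n_1$ cuts. Choosing $n_1$ with $2C\le e^{\chi n_1/4}$, we obtain
$$
\|G(n,k)\|\le2C^2e^{-3\chi|n-k|/4+\chi\ell(k)/2}.
$$
Since $\ell(n)\le\ell(k)+|n-k|$, it follows that
\begin{equation}\label{eq:green}
\sum_k\|G(n,k)\|e^{-\chi\ell(k)}\le C'e^{-\chi\ell(n)/2}.
\end{equation}

Let $R_n=\exp_{y_{n+1}}^{-1}\circ f_{\sigma^nz}\circ\exp_{y_n}-A_n$. These maps are defined on balls of a fixed radius and have uniformly bounded second derivatives. The quantities $R_n(0)$ and $DR_n(0)$
are $O(\eta)$ if $n+1$ is one of the $t_j$, and vanish otherwise. For small vectors $\xi_n\in T_{y_n}M$, the points $\exp_{y_n}\xi_n$ form an orbit exactly when
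$\xi_{n+1}=A_n\xi_n+R_n(\xi_n)$.

Use the norm $\|\xi\|=\sup_n|\xi_n|e^{\chi\ell(n)/2}$. On a small ball for this norm, the orbit equation is equivalent to $\xi=\Phi(\xi)$, where
$$
\Phi(\xi)_n=\sum_kG(n,k)R_{k-1}(\xi_{k-1}).
$$
Indeed, $\Phi(\xi)_{n+1}=A_n\Phi(\xi)_n+R_n(\xi_n)$, and a bounded solution of $\zeta_{n+1}=A_n\zeta_n$ is zero. To see the latter, note that $G(n,k)\zeta_k$ equals $\pi^s_n\zeta_n$ for $k\le n$ and $-\pi^u_n\zeta_n$ for $k>n$,
and let $k=t_j\to\mp\infty$.

For $\|\xi\|,\|\xi'\|\le\delta'$, we have $|R_{k-1}(0)|=O(\eta e^{-\chi\ell(k)})$ and
$$
|R_{k-1}(\xi_{k-1})-R_{k-1}(\xi'_{k-1})|=O\big((\delta'+\eta)e^{-\chi\ell(k)}\|\xi-\xi'\|\big).
$$
By \eqref{eq:green}, $\|\Phi(0)\|=O(\eta)$ and $\Phi$ has Lipschitz constant $O(\delta'+\eta)$ on the ball of radius $\delta'$. Fix $\delta'$ small. For $\eta$ small enough, $\Phi$ is a contraction of this ball into itself, and its
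fixed point has norm $O(\eta)$. This proves the lemma with $\delta_1=\delta'/2$ and $C_1$ large. The fixed point is measurable, being the limit of $\Phi^i(0)$.
\end{proof}

Fix $\eta=\delta_1/(2C_1)$. The pairs $(x,\pi^u_w)$ for $w=(z,x)\in\Gamma$ lie in a bounded subset of a finite-dimensional space. So $\Gamma$ has a finite measurable partition
$\Gamma_1,\ldots,\Gamma_J$ such that any two points of one cell over the same $z$ are $\eta$-close. The number $J$ can be kept fixed over all extensions of $Z$.

\begin{lem}\label{lem:splice}
Let $\mu_1\ne\mu_2$ be ergodic relative equilibrium states. For $\nu$-a.e.\ $z$, there is no cell whose fibre over $z$ has positive measure for both $\mu_{1,z}$ and $\mu_{2,z}$.
\end{lem}

\begin{proof}
Suppose otherwise. Then the joining with conditional measures $\mu_{1,z}\times\mu_{2,z}$ gives positive mass to the set of $(z,x,y)$ for which $(z,x)$ and $(z,y)$ lie in the same cell.
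This joining has relative entropy $h(\mu_1)+h(\mu_2)$. Almost all of its ergodic components are joinings of $\mu_1$ and $\mu_2$, so by subadditivity almost all have the same relative entropy.
Choose such a component $\lambda$ that gives the set positive mass.

Constant disks show that $\int\phi\,d\mu_1\le P_{u-1}(T)<P$, so $h(\mu_1)>0$. Hence $\lambda$ is aperiodic, and the set has a subset $\Delta_0$ of measure $\beta_0>0$ whose return times are at least $n_1$.

Since $\mu_1\ne\mu_2$, there is a bounded measurable function $g$ on $Z\times M$, uniformly Lipschitz in $x$, with $\int g\,d\mu_1=0$ and $\int g\,d\mu_2=1$. Let $W_L$ be the set of $(z,x,y)$ such that the averages of
$g$ over the times $[-L,0)$ and $[0,L)$ are both within $\frac1{10}$ of $0$ along the orbit of $x$, and both within $\frac1{10}$ of $1$ along the orbit of $y$. Then $\lambda(W_L)\to1$ as $L\to\infty$.

We shall choose a small $\gamma\in(0,\beta_0)$, then a large $L$ with $\lambda(W_L)\ge1-\gamma/2$, and then a small $p>0$. The constants $C_2,C_3$ below depend on none of these. Put $\Delta=\Delta_0\cap W_L$,
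$\beta=\lambda(\Delta)\ge\beta_0/2$ and $q=\beta p$.

Let $(z,x,y)$ have law $\lambda$. Declare each visit of its orbit to $\Delta$ to be a \emph{switching time} independently with probability $p$. Let $I_n$ be the indicator that $n$ is a switching time, so that
$\Prob(I_n=1)=q$. Define $\zeta_n\in\Z/2$ by $\zeta_n=\zeta_{n-1}+I_n$, where $\zeta_0$ is uniform and independent of everything else. The system generated by $(z,x,y,\zeta)$ is measure-preserving, and its entropy relative to $Z$ is
\begin{equation}\label{eq:total}
h(\mu_1)+h(\mu_2)+\beta H(p),
\end{equation}
where $H(p)=-p\log p-(1-p)\log(1-p)$.

Almost surely the switching times are unbounded in both directions. Let $\ell(n)$ be the distance from $n$ to the nearest one. Lemma \ref{lem:shadow} gives an orbit $\tilde x$ that follows $x$ when $\zeta_n=0$ and $y$ when $\zeta_n=1$, and an orbit
$\tilde y$ that does the opposite. By uniqueness the construction commutes with the dynamics. So the laws $\tilde\mu_1,\tilde\mu_2$ of $(z,\tilde x_0)$ and $(z,\tilde y_0)$ belong to $\MM$.

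If $\alpha$ is the H\"older exponent of $\phi$, the expectation of $e^{-\alpha\chi\ell(0)/2}$ is at most $q\sum_ne^{-\alpha\chi|n|/2}$. Therefore
\begin{equation}\label{eq:potential}
\int\phi\,d\tilde\mu_1+\int\phi\,d\tilde\mu_2\ge\int\phi\,d\mu_1+\int\phi\,d\mu_2-C_2q.
\end{equation}

Next, $(z,\tilde x,\tilde y,\zeta)$ determines $(x,y)$. If $(x',y')$ gives the same data, then
$$
|x_n-x_n'|\le2C_1\eta e^{-\chi\ell(n)/2}=\delta_1e^{-\chi\ell(n)/2}\quad\text{for all }n.
$$
The uniqueness in Lemma \ref{lem:shadow}, with every $x^j$ equal to $x$, gives $x'=x$. Similarly $y'=y$.

Let $Y$ be the indicator of the event that the averages of $g$ along $\tilde x$ over $[-L,0)$ and $[0,L)$ differ by at least $\frac12$. It is a function of $(z,\tilde x)$. As $\zeta$ is determined by $\zeta_0$ and the $I_n$,
its entropy relative to $(z,\tilde x)$ is at most $H(I_0\mid Y)$. Comparing with \eqref{eq:total}, we obtain
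\begin{equation}\label{eq:entropy}
h(\mu_1)+h(\mu_2)+\beta H(p)\le h(\tilde\mu_1)+h(\tilde\mu_2)+H(I_0\mid Y).
\end{equation}

To estimate the last term, suppose that $(z,x,y)\in W_L$ and that $[-L,L]$ contains no switching time other than possibly $0$. Then $\sum_{|n|\le L}e^{-\chi\ell(n)/2}$ is bounded independently of $L$.
So each of the two averages along $\tilde x$ is within $C_3/L$ of the average along the orbit it follows. We take $L\ge10C_3$. The two averages then differ by at least $\frac6{10}$ if $I_0=1$, and by at most $\frac4{10}$ if $I_0=0$.
Thus $Y=I_0$ in this situation. For small $p$ it follows that
$$
\Prob(Y=1)\le\gamma/2+(2L+1)q\le\gamma,\qquad\Prob(I_0=1,\,Y=0)\le q':=2Lpq.
$$
For $0<a\le c$ we have $cH(a/c)\le a\log(ec/a)$, and the right side increases in both $a$ and $c$. Hence, as $p\to0$,
$$
H(I_0\mid Y)\le q\log\frac{e\gamma}q+q'\log\frac e{q'}=q\log\frac{e\gamma}q+o(q).
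$$
On the other hand, $\beta H(p)\ge q\log(\beta/q)$. Combining these bounds with \eqref{eq:potential} and \eqref{eq:entropy} gives
$$
2P\ge\sum_{i=1}^2\Big(h(\tilde\mu_i)+\int\phi\,d\tilde\mu_i\Big)\ge2P+q\Big(\log\frac{\beta_0}{2e\gamma}-C_2-o(1)\Big).
$$
If $\gamma$ is chosen so that the logarithm exceeds $C_2+1$, this is false for small $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:exist} gives existence, and Theorem \ref{thm:block} gives the signs of the exponents. Let $\mu_1,\ldots,\mu_k$ be distinct ergodic relative equilibrium states.
By Lemma \ref{lem:splice}, for a.e.\ $z$ each of the $J$ cells has positive measure for at most one of the $\mu_{i,z}$. So the $\mu_{i,z}$-measures of the fibre of $\Gamma$ sum to at most $J$.
Integrating and using $\mu_i(\Gamma)\ge\frac12$ gives $k\le2J$. The same bound holds over every invertible ergodic extension of $Z$.

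It remains to bound the multiplicity of an ergodic relative equilibrium state $\mu$. Let $(\Omega,\omega)$ be its relative Pinsker factor. Write $\mu_v$, $v\in\Omega$, for the conditional measures of $\mu$ over this factor, regarded as measures on $M$.
After discarding a null set, $\mu_v$ and $\mu_{v'}$ are mutually singular whenever $v\ne v'$ lie over the same point of $Z$.

Suppose that the multiplicity is at least $n$. Then the $n$-fold relatively independent self-joining of $\Omega$ over $Z$ gives positive mass to the invariant set of tuples $(v_1,\ldots,v_n)$ with distinct entries.
Choose an ergodic component $Z'$ carried by this set, with all marginals equal to $\omega$. It is an ergodic extension of $Z$.

For $1\le i\le n$, let $\mu^{(i)}$ be the invariant measure on $Z'\times M$ whose conditional measure over $(v_1,\ldots,v_n)$ is $\mu_{v_i}$. Its entropy relative to $Z'$ is the entropy of $\mu$ relative to $\Omega$.
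This equals $h(\mu)$, because $\Omega$ has zero entropy relative to $Z$. The integral of $\phi$ is also unchanged. So the $\mu^{(i)}$ are $n$ mutually singular relative equilibrium states over $Z'$.
Their ergodic components include at least $n$ distinct relative equilibrium states, and hence $n\le2J$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surface}]
By compactness, some $\mu_0\in\MM$ maximizes $\int\phi\,d\mu$. If $P=\int\phi\,d\mu_0$, then $\mu_0$ is a relative equilibrium state with $h(\mu_0)=0$. So we may assume that $P>\int\phi\,d\mu_0$.

By \eqref{eq:crude} and Theorem \ref{thm:VP} for the zero potential, $h\le d\Lambda$ on $\MM$. A single point is a separated set, so Theorem \ref{thm:VP} for the potential $t\phi$ gives
$$
tP_0(T)\le d\Lambda+t\int\phi\,d\mu_0\qquad(t>0).
$$
Letting $t\to\infty$ shows that $P_0(T)\le\int\phi\,d\mu_0<P$. The same argument applies to $T^{-1}$, so \eqref{eq:hyp} holds with $u=1$.
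\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:buzzi}]
If $h_{\mathrm{top}}(f)=0$, then $d_u(f)=d_u(f^{-1})=0$ and $f$ is not entropy-hyperbolic. Otherwise $u=d_u(f)$ and $d-u=d_u(f^{-1})$ are both at least $1$, and their minimality is exactly \eqref{eq:hyp} for $\phi=0$.
Apply Theorem \ref{thm:main} with $Z$ a point.
\end{proof}

\end{document}
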